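\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\cB}{\mathcal B}\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Nonperturbative localization]{Nonperturbative Anderson localization of
quasi-periodic operators via dynamical rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Anderson localization for one-frequency long-range operators with any
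non-constant analytic potential and any Diophantine frequency, under a smallness
condition on the hopping that does not involve the frequency. For Schr\"odinger
operators with trigonometric polynomial potentials, we prove it wherever the
Lyapunov exponent is positive. In both cases the exceptional phases have
Hausdorff dimension zero.
\end{abstract}
\maketitle

\section{Introduction}

We study the long-range quasi-periodic operator on $\ell^2(\Z)$
\begin{equation}\label{op}
(H_{v,\varepsilon w,\alpha,x}u)_n=\varepsilon\sum_{k\in\Z}w_ku_{n+k}+v(x+n\alpha)u_n,
\end{equation}
where $v:\T\to\R$ is analytic and $w_k=\overline{w_{-k}}$ decays exponentially.
Nearest-neighbour hopping gives the Schr\"odinger operator
\begin{equation}\label{schr}
(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n,
\end{equation}
whose Lyapunov exponent we denote by $L(E)$. The choice $v=2\lambda\cos2\pi x$
is the almost Mathieu operator (AMO). \emph{Anderson localization} (AL) means
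pure point spectrum with exponentially decaying eigenfunctions.

Localization theorems come in two kinds. At a \emph{fixed phase}, Bourgain and
Goldstein \cite{BG} proved AL for \eqref{schr} in the region $L>0$, after removing
an implicit null set of frequencies. At a \emph{fixed frequency}
$\alpha\in DC$,\footnote{That is, $\|k\alpha\|_{\T}\ge\gamma|k|^{-\tau}$ for some
$\gamma,\tau>0$ and all $k\neq0$.} the known results follow three lines.

\begin{itemize}
\item Nonperturbative methods: Jitomirskaya \cite{Jit} proved AL for the AMO with
$\lambda>1$ and a.e.\ phase. Bourgain and Jitomirskaya \cite{BJ} treated
\eqref{op} with cosine potential, with a threshold independent of $\alpha$.
Han--Schlag \cite{HS} and Ge--Jitomirskaya \cite{GJ} obtained results for
acceleration one, or Type~I, operators.

\item Multi-scale analysis and KAM: after the work of Fr\"ohlich--Spencer--Wittwer
\cite{FSW} and Sinai \cite{Sin} on cosine-type potentials, Eliasson \cite{Eli}
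proved pure point spectrum for large analytic potentials. Cao, Shi and Zhang
\cite{CSZ} proved AL for large analytic potentials on $\Z^d$.

\item Reducibility of the dual cocycle: Wang, You and Zhou \cite{WYZ} proved AL
for a.e.\ $x$ for the $\Z^d$ version of \eqref{op}, when $v$ is a trigonometric
polynomial and $|\varepsilon|<\varepsilon_0(\alpha,v,w)$. Li, Wang, You and Zhou
\cite{LWYZ} extended this to all non-constant analytic $v$.
\end{itemize}

The last two lines allow general potentials, but their thresholds depend on the
Diophantine constants of $\alpha$. Cantor spectrum is now known at fixed frequency
throughout $\{L>0\}$ \cite{GJY,HSY}, but we know of no fixed-frequency
localization theorem for general potentials outside the perturbative regime.
We prove two.

\begin{theorem}\label{thmA}
Let $v$ be real analytic and non-constant, and let $\kappa>0$. There is
$\varepsilon_0=\varepsilon_0(v,\kappa)>0$ with the following property. If
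$\sum_k|w_k|e^{\kappa|k|}\le1$, $|\varepsilon|<\varepsilon_0$ and $\alpha\in DC$,
then $H_{v,\varepsilon w,\alpha,x}$ has AL for all $x$ outside a set of Hausdorff
dimension zero. For these $x$, each eigenfunction satisfies
$\limsup_{|n|\to\infty}|n|^{-1}\log|u_n|\le-\kappa/2$.
\end{theorem}

\begin{theorem}\label{thmB}
Let $v$ be a non-constant real trigonometric polynomial and $\alpha\in DC$. For
all $x$ outside a set of Hausdorff dimension zero, $H_{v,\alpha,x}$ has pure point
spectrum in $\{E:L(E)>0\}$, and each eigenfunction with eigenvalue $E$ in this set
satisfies
\[
\lim_{|n|\to\infty}\frac{\log(|u_n|^2+|u_{n+1}|^2)}{2|n|}=-L(E).
\]
\end{theorem}

For instance, if $v=\sum_{|k|\le l}v_ke^{2\pi ikx}$ with $|v_l|>1$, then Herman's
bound $L\ge\log|v_l|$ \cite{Her} gives AL on the whole spectrum for every
$\alpha\in DC$. Some phases must be excluded in general \cite{JS}. Our improvement
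of \cite{WYZ,LWYZ,CSZ} concerns $d=1$ only; for $d\ge2$, Bourgain's examples
\cite{Bou} indicate that no frequency-independent threshold should be expected.
Whether Theorem~\ref{thmB} holds for all analytic $v$ is not settled here.

Let us describe the proof. As in \cite{WYZ}, we discard a zero-dimensional set of
energies and show that solutions at the other energies decay. We use neither
Eliasson's theorem nor a KAM scheme. A double resonance at distance $n$ produces a
matrix function, with Fourier modes of size about $n$, that almost commutes with
the dual cocycle. Such approximate symmetries are rigid in the energy. If they
exist on a set that is not too small, they spread, with a controlled loss of
precision, to every complex energy in a connected domain. This is impossible if
the dual Lyapunov spectrum is simple at one such energy.

Several ingredients are adapted from earlier work. Large deviation estimates from
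subharmonicity, and the reduction to double resonances, go back to \cite{BG,GS}.
Lemma~\ref{thouless} is a case of Deninger's formula \cite{Den}, and the comparison
of \eqref{one} with \eqref{two} is a version of the multiplicative Jensen formula
\cite{GJYZ}. Finite-dimensional dual cocycles for analytic $v$ were constructed,
by other means, in \cite{GJ,LWYZ}. The propagation argument was suggested by
Gonchar's quasi-analyticity of functions with fast rational approximation
\cite{Gon}.

\section{Subcritical cocycles and dynamical rigidity}

Fix $\alpha\in DC$ and write $e(t)=e^{2\pi it}$. For an analytic $m\times m$
matrix function $B(\theta)=\sum B_ke(k\theta)$, put
\[
\|B\|_h=\sum\|B_k\|e^{h|k|},\qquad B^y(\theta)=\sum B_ke^{ky}e(k\theta).
\]
Let $L_1(B)\ge\dots\ge L_m(B)$ be the Lyapunov exponents of $(\alpha,B)$, and set
$L^k=L_1+\dots+L_k$ and $G(B)=\sum_j\max(L_j,0)=\max_{0\le k\le m}L^k$.

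\begin{theorem}[\cite{AJS}]\label{ajs}
For irrational $\alpha$ and analytic $B$:
\begin{enumerate}
\item[(i)] $L^k(B)\in[-\infty,\infty)$ is continuous in $B$;
\item[(ii)] $y\mapsto L^k(B^y)$, if finite, is convex with slopes in $\frac1{m!}\Z$;
\item[(iii)] if $L_k>L_{k+1}$ and $L^k(B^y)$ is affine near $y=0$, then
$(\alpha,B)$ has a dominated splitting of index $k$, with analytic bundles.
\end{enumerate}
\end{theorem}

A set $\cB$ of cocycles is \emph{$h$-subcritical} if it is compact for
$\|\cdot\|_{2h}$ and $L_j(B^y)=L_j(B)$ for all $B\in\cB$, all $j$ and all
$|y|\le h$. A \emph{subcritical family} on an open set $\Omega\subset\C$ is a
family of $\mathrm{GL}(m,\C)$ cocycles $A_E$ such that, for each compact
$\cK\subset\Omega$ and some $h>0$, the set $\{A_E\}_{E\in\cK}$ is $h$-subcritical
and $E\mapsto A_E$ is $\|\cdot\|_{2h}$-holomorphic near $\cK$. Then the cocycles
$\Ad A_E:X\mapsto A_EXA_E^{-1}$, whose exponents are the $L_i-L_j$, also form a
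subcritical family.

Identify $L^2(\T,\C^m)$ with $\ell^2(\Z,\C^m)$ by Fourier series, and define
\[
(K_tf)(\theta)=(K_t(B)f)(\theta)=e(t)f(\theta+\alpha)-B(\theta)f(\theta),
\qquad t\in\T.
\]
An \emph{$s$-mode in an interval $\Lambda\subset\Z$} is a unit vector $f$,
with $f_k=0$ for $k\notin\Lambda$, such that $\|K_tf\|\le e^{-s}$.
The main step of the paper is the following rigidity statement.

\begin{proposition}\label{rigid}
Let $A_E$ be a subcritical family on a connected open set $\Omega$, and suppose
that $A_{E_0}$ has $m$ distinct Lyapunov exponents for some $E_0\in\Omega$. Let
$Z_n$ be the set of $E$ for which $K_0(\Ad A_E)$ has a $\sqrt n$-mode in $[n,n^2]$
or in $[-n^2,-n]$. Then $\cS=\limsup_nZ_n$ has Hausdorff dimension zero.
\end{proposition}

We prove it at the end of this section. Below, $C,c>0$ may depend on $\alpha$ and
on the family of cocycles, and may change from line to line.

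\subsection{Determinants}
Let $U,V$ be unitaries with $UV=e(\alpha)VU$. Matrices over the algebra they
generate carry the trace $\Tr\sum a_{jk}V^kU^j=\tr a_{00}$. Put
\[
D_\eta(X)=\tfrac12\Tr\log(X^*X+\eta^2),\qquad D(X)=\lim_{\eta\downarrow0}D_\eta(X).
\]
This is the logarithm of the Fuglede--Kadison determinant \cite{FK}. It satisfies
$D(XY)=D(X)+D(Y)$ and $D(e^Y)=\operatorname{Re}\Tr Y$, so it vanishes on unitaries
and on unipotent triangular matrices. We use two representations on $\ell^2(\Z)$:
\[
U=\diag(e(t+k\alpha)),\ (Vf)_k=f_{k-1};\qquad\text{and}\qquad
V=\diag(e(\theta+k\alpha)),\ (Uf)_k=f_{k+1}.
\]
In both, $\Tr X$ is the phase average of the trace of the $(0,0)$ block of $X$.
In the first, $U-B(V)$ is $K_t$, where $B(V)=\sum B_kV^k$.

For an operator $T$ with finite-dimensional domain, let
$J_\eta(T)=\frac12\log\det(T^*T+\eta^2)$ and $J=J_0$. Let $P=P_\Lambda$ be the
projection onto an interval $\Lambda$; we regard $XP$ as defined on the range of
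$P$. If $X$ has an exponentially decaying kernel and $M=X^*X$, then
\begin{equation}\label{szego}
0\le J_\eta(XP)-\tfrac12\tr P\log(M+\eta^2)P
\le\eta^{-4}\|(1-P)MP\|_{HS}^2\le C\eta^{-4}.
\end{equation}
This is the inequality of \cite{LS}. To see it, take an orthonormal eigenbasis
$\phi_j$ of $PMP$. Apply Jensen's inequality and Taylor's formula to the spectral
measure of $M$ at $\phi_j$, whose variance is $\|(1-P)M\phi_j\|^2$.
Averaging \eqref{szego} over the phase gives
\begin{equation}\label{mean}
|\Lambda|D(X)\le\int_\T J(XP_\Lambda)\le|\Lambda|D_\eta(X)+C\eta^{-4}.
\end{equation}

\begin{lemma}\label{thouless}
For real $s$, $D(e^sU-B(V))=\sum_j\max(L_j(B),s)$.
\end{lemma}
\begin{proof}
By scaling we may take $s=0$. Use the second representation, with
$T=(U-B(V))P_{[1,N]}$. The first $N$ nonzero block rows of $T$ form a unipotent
triangular matrix. Eliminating them gives
\[
\det T^*T=\det\Big(I+\sum_{j=1}^N\Phi_j\Phi_j^*\Big),\qquad
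\Phi_j=B(\theta+N\alpha)\cdots B(\theta+j\alpha).
\]
This is at least $\max_k\|\wedge^k\Phi_1\|^2$. By Cauchy--Binet it is also a sum
of $O(N^m)$ squared norms of wedges of columns of $\Phi_{j_1},\dots,\Phi_{j_k}$,
with $j_1\ge\dots\ge j_k$ and $0\le k\le m$. Factor out $\wedge^k\Phi_{j_1}$ and
repeat with the remaining $k-1$ vectors. Each wedge is then bounded by a product
of norms of exterior powers of the cocycle over disjoint time intervals. By unique
ergodicity \cite{Fur}, this product is at most $e^{NG(B)+o(N)}$. Thus
$N^{-1}\int J(T)\to G(B)$, and \eqref{mean} concludes the proof.
\end{proof}

Write $S_N\varphi=N^{-1}\sum_{j=1}^N\varphi(\cdot+j\alpha)$. Since $\alpha\in DC$,
there is $\sigma_0\in(0,1)$ such that
\begin{equation}\label{birk}
\Big|S_N\varphi-\int\varphi\Big|\le C\operatorname{Lip}(\varphi)N^{-\sigma_0}.
\end{equation}
Put $\sigma_1=\sigma_0/3$.

\begin{lemma}\label{poly}
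Let $F\ne0$ be a polynomial of degree at most $p$ with values in a Hilbert space,
and let $\varphi(t)=\log\|F(e(t))\|$. Then
$S_N\varphi\le\int\varphi+CpN^{-\sigma_1}$ everywhere. For $s\ge1$, we have
$S_N\varphi\ge\int\varphi-Cp(N^{-\sigma_1}+s/N)$ outside a set of measure less
than $e^{-s}$.
\end{lemma}
\begin{proof}
Up to a constant, $\log\|F\|$ is the logarithmic potential of a measure of mass at
most $p$. So consider $\varphi_\zeta(t)=\log|e(t)-\zeta|-\log^+|\zeta|$, which has
mean zero. By inversion we may assume $|\zeta|\le1$. Let
$\theta_\zeta=\arg\zeta/2\pi$.

Truncate $\varphi_\zeta$ from below at $\log\rho$, where $\rho=N^{-\sigma_0/2}$.
The result has mean $O(\rho)$ and Lipschitz constant $O(1/\rho)$. By
\eqref{birk}, the truncation affects $O(N\rho)$ of the points $t+j\alpha$. At all
of them except the one closest to $\theta_\zeta$, the Diophantine condition gives
$\varphi_\zeta\ge-C\log N$. Hence
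\[
\log\min_{1\le j\le N}\|t+j\alpha-\theta_\zeta\|_\T-CN^{1-\sigma_1}
\le NS_N\varphi_\zeta(t)\le CN^{1-\sigma_1}.
\]
On any set of measure $e^{-s}$, the logarithm on the left has average at least
$-s-\log N-C$. Integrating in $\zeta$ gives both claims.
\end{proof}

\subsection{Deviations and modes}
Define the \emph{deviation} $d_\Lambda(t)=|\Lambda|G(B)-J(K_tP_\Lambda)$.

\begin{lemma}\label{basic}
Let $\cB$ be $h$-subcritical. There are $C_0$ and $\Delta=\Delta(N)=o(N)$ such
that the following hold for all $B\in\cB$ and all intervals $\Lambda$ of large
length $N$.
\begin{enumerate}
\item[(a)] $d_\Lambda\ge-\Delta$, and $d_\Lambda\ge d_{\Lambda'}-2\Delta$ for every
subinterval $\Lambda'\subset\Lambda$.
\item[(b)] For $s\ge1$, the set $\{t:d_\Lambda(t)>C_0(s+\Delta)\}$ has measure
less than $e^{-s}$.
\item[(c)] If $s\ge\Delta$ and $d_\Lambda(t)\ge4C_0s$, then $K_t$ has an $s$-mode
in $\Lambda$.
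\item[(d)] If $a\in\Lambda$, $W=\diag(e^{-h|k-a|})$, $d_\Lambda(t)<\infty$ and
$f$ is a polynomially bounded sequence, then
\[
|f_a|\le e^{2d_\Lambda(t)+4\Delta}\big(\|WK_tf\|+\|W(1-P_\Lambda)f\|\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\omega(\eta)$ be the supremum of $D_\eta(U-B^y(V))-G(B)$ over $B\in\cB$ and
$|y|\le h$. By Lemma~\ref{thouless}, Theorem~\ref{ajs}(i) and Dini's theorem,
$\omega(\eta)\to0$ as $\eta\to0$. Take $\eta=N^{-\sigma_1/8}$, and put
$W_y=\diag(e^{-y|k-a|})$ and $T_y=W_yK_tW_y^{-1}P_\Lambda$. We claim that, for
$|y|\le h$ and all intervals with $|\Lambda|\le N$,
\begin{equation}\label{upper}
J_\eta(T_y)\le|\Lambda|G(B)+\Delta,\qquad
\Delta:=N\omega(\eta)+CN^{1-\sigma_1/2}.
\end{equation}
Indeed, $W_yK_tW_y^{-1}$ agrees with $K_t(B^{-y})$ on the sites $k\ge a$ and with
$K_t(B^y)$ on the sites $k<a$. In all three operators, the entries linking these
half-lines have bounded absolute sum. So $T_y^*T_y$ is the direct sum of the Gram
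matrices of $K_t(B^{\mp y})$ on the two parts of $\Lambda$, up to an error of
bounded trace norm. This error changes $J_\eta$ by at most $C\eta^{-2}$. Apply
\eqref{szego} to each summand. Then apply \eqref{birk} to the trace of the $(0,0)$
block of $\log(K_t^*K_t+\eta^2)$, which is $C\eta^{-2}$-Lipschitz in $t$. This
proves \eqref{upper}.

(a) By Fischer's inequality, $J(K_tP_\Lambda)$ is subadditive in $\Lambda$.
Combine this with \eqref{upper} for $y=0$.

(b) We may take $\Lambda=[1,N]$. Let $\varphi(t)=J(K_tP_{[1-N,N]})$. It is the
log-norm of a top exterior power, which is a polynomial of degree $2mN$ in $e(t)$.
By \eqref{mean}, $\int\varphi\ge2NG$. For $1\le j\le N$, the value
$\varphi(t+j\alpha)$ corresponds to the interval $[1-N+j,N+j]\supset\Lambda$.
Subadditivity and \eqref{upper} give
$S_N\varphi(t)\le J(K_tP_\Lambda)+NG+2\Delta$. Now apply Lemma~\ref{poly}.

(c) By (b), there is $t'$ with $|t'-t|\le e^{-2s}$ and $d_\Lambda(t')\le3C_0s$.
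If there is no $s$-mode at $t$, all singular values of $K_tP_\Lambda$ exceed
$e^{-s}$. Passing to $t'$ multiplies each by at most $1+2\pi e^{-s}$. Hence
$d_\Lambda(t)\le3C_0s+1$, a contradiction.

(d) By Cauchy--Binet, $\det T_y^*T_y$ is the sum of the squared moduli of the
maximal minors of $T_y$. Each minor equals the corresponding minor of $T_0$ times
$e^{y\beta}$, with $\beta$ real and independent of $y$. So Cauchy--Schwarz gives
\[
2J(T_0)\le J(T_h)+J(T_{-h}).
\]
If $\mu$ is the least singular value of $T_h$, then
$J(T_h)\le J_\eta(T_h)+\log(\mu/\eta)$. With \eqref{upper}, this yields
$\mu\ge e^{-2d_\Lambda-3\Delta}$. Finally,
\[
\mu|f_a|\le\mu\|WP_\Lambda f\|\le\|WK_tP_\Lambda f\|
\le\|WK_tf\|+C\|W(1-P_\Lambda)f\|.\qedhere
\]
\end{proof}

\begin{lemma}\label{rate}
Let $\cB$ be $h$-subcritical. There is $\sigma\in(0,1)$ such that
Lemma~\ref{basic} holds with $h/2$ in place of $h$ and
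$\Delta(N)=CN^{1-\sigma}$. Moreover, $|G(B)-G(B')|\le C\|B-B'\|_0^\sigma$ on $\cB$.
\end{lemma}
\begin{proof}
Put $h'=h/2$. The set $\cB'=\{B^y:B\in\cB,\ |y|\le h'\}$ is $h'$-subcritical, and
we apply Lemma~\ref{basic} to it. Let $r$ be large and $\eta=e^{-h'r}$. Let
$\Pi_t$ be the spectral projection of $K_t^*K_t$ onto $[0,\eta^2]$. If
$d_{[-r,r]}(t)\le h'r/8$, then (d) gives $|f_0|\le e^{-h'r/2}$ for every unit
vector $f$ in the range of $\Pi_t$. Hence $\tr(\Pi_t)_{00}\le m\eta$. By (b), the
remaining $t$ have measure at most $e^{-cr}$. Thus
$\int\tr(\Pi_t)_{00}\,dt\le C\eta^c$, and this bound extends to all small $\eta$
by monotonicity.

Integrating $\frac12\log(1+\eta^2/\lambda)$ against this spectral distribution
gives $0\le D_\eta(U-B(V))-G(B)\le C\eta^c$ on $\cB'$. The first claim now follows
from \eqref{upper}. The second follows by optimizing in $\eta$, since
$D_\eta(U-B(V))$ is $C\eta^{-2}$-Lipschitz in $B$.
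\end{proof}

\subsection{Propagation in the energy}
Fix a subcritical family $A_E$ and a compact set $\cK\subset\Omega$. Choose
$h,\sigma$ so that the conclusions of Lemmas~\ref{basic} and \ref{rate} hold for
$\{\Ad A_E\}_{E\in\cK}$, with $\Delta(N)=CN^{1-\sigma}$. Let $Z(\Lambda,s)$ be the
closed set of $E\in\cK$ for which $K_0(\Ad A_E)$ has an $s$-mode in $\Lambda$.
Write $\D(z,\rho)$ for closed discs. A \emph{Frostman measure} is a measure $\nu$
with $\nu(\D(z,\rho))\le C\rho^b$ for some $b>0$ and all discs.

\begin{lemma}\label{step}
Let $\nu$ be a Frostman measure, $q\ge q_0(\nu,\cK)$ and $R=q^{-2/\sigma}$.
Suppose that $\D(E_1,4R)\subset\cK$, $s\ge q^{2/\sigma}$, $|\Lambda|\le e^qs$, and
\[
\nu\big(Z(\Lambda,s)\cap\D(E_1,R)\big)\ge e^{-q}.
\]
Then $\D(E_1,2R)\subset Z(\Lambda',s/q^2)$ for some interval $\Lambda'$ of length
at most $4s/h$, contained in the $4s/h$-neighbourhood of $\Lambda$.
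\end{lemma}
\begin{proof}
Let $r=\lfloor s/h\rfloor$. All deviations are taken at $t=0$ and regarded as
functions of $E$. Let $E\in Z(\Lambda,s)$, with mode $f$, and choose $a$ with
$|f_a|\ge|\Lambda|^{-1/2}$. Since $\log|\Lambda|=o(r)$, Lemma~\ref{basic}(d) gives
$d_{[a-r,a+r]}(E)\ge hr/2-o(r)$. By (a), $d_{\Lambda'}(E)\ge hr/3$ for an interval
$\Lambda'=[(i-1)r,(i+2)r]$, and at most $Ce^q$ values of $i$ can occur. So for a
single $\Lambda'$, the compact set
\[
Z'=\{E\in\D(E_1,R):d_{\Lambda'}(E)\ge hr/3\}
\]
satisfies $\nu(Z')\ge e^{-3q}$.

The function
\[
\varphi(E)=J\big(K_0(\Ad A_E)P_{\Lambda'}\big)-|\Lambda'|G(\Ad A_{E_1})-C_1r/q^2
\]
is subharmonic, being the log-norm of a holomorphic exterior power minus a
constant. For suitable $C_1$, part (a) and Lemma~\ref{rate} give $\varphi\le0$ on
$\D(E_1,4R)$ and $\varphi\le-hr/3$ on $Z'$.

Let $p$ be the Green potential in $\D(E_1,4R)$ of the normalized restriction of
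$\nu$ to $Z'$. Then $p\ge c$ on $\D(E_1,2R)$, and everywhere
\[
p\le\int_0^1\min(1,Ce^{3q}\rho^b)\,\frac{d\rho}\rho\le C_2q.
\]
The maximum principle on $\D(E_1,4R)\setminus Z'$ gives
$\varphi\le-hrp/(3C_2q)$. Therefore
$d_{\Lambda'}(E)\ge cr/q-2C_1r/q^2\ge c's/q$ throughout $\D(E_1,2R)$. Since
$\Delta(|\Lambda'|)\le Cs/q^2$, Lemma~\ref{basic}(c) supplies the required modes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rigid}]
Suppose that $\dim_H\cS>0$. By Frostman's lemma, there is a Frostman probability
measure $\nu$ carried by $\cS\cap\cK_0$, for some closed disc
$\cK_0\subset\Omega$. Let $\cK\subset\Omega$ be a compact neighbourhood of the
union of $\cK_0$ and a polygonal path from $\cK_0$ to $E_0$. By Borel--Cantelli,
there are arbitrarily large $n$ with $\nu(Z(\Lambda_0,\sqrt n))\ge n^{-2}$, where
$\Lambda_0=[n,n^2]$ or $[-n^2,-n]$. We treat the first case; the second is the same.

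Put $q_1=3\log n$ and $R_1=q_1^{-2/\sigma}$. Cover $\cK_0$ by $O(R_1^{-2})$ discs
of radius $R_1$ centred in $\cK_0$. One of them, $\D(E_1,R_1)$, meets
$Z(\Lambda_0,\sqrt n)$ in $\nu$-measure at least $e^{-q_1}$. Lemma~\ref{step} gives
\[
\D(E_1,2R_1)\subset Z(\Lambda_1,s_1),\qquad s_1=\sqrt n/q_1^2,\qquad
|\Lambda_1|\le Cq_1^2s_1.
\]

From now on apply Lemma~\ref{step} to planar Lebesgue measure, with
$q=(\log\log n)^2$ and $R=q^{-2/\sigma}$. Since $\pi R_1^2\ge e^{-q}$ and
$Cq_1^2\le e^q$, we get $\D(E_1,2R)\subset Z(\Lambda_2,s_1/q^2)$. We may now move
the centre by a distance at most $R$ and apply the lemma again. After $O(1/R)$
steps we reach $E_0$. In total $s$ has been divided by
\[
q_1^2\,q^{O(1/R)}=\exp\big((\log\log n)^{O(1)}\big)=n^{o(1)},
\]
so $s\ge n^{1/3}$ at every step, as the lemma requires. The values of $s$ decrease
geometrically, so all the intervals stay within $O(\sqrt n)$ of $\Lambda_0$.
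Hence $K_0(\Ad A_{E_0})$ has an $n^{1/3}$-mode $X$ in $[n/2,2n^2]$.

On the other hand, Theorem~\ref{ajs}(iii) splits $\C^m$ into analytic
$A_{E_0}$-invariant line bundles. Complex line bundles over $\T$ are analytically
trivial, so $A_{E_0}$ is analytically conjugate to a diagonal cocycle. Its entries
have winding number zero, because the exponents do not depend on $y$. Since
$\alpha\in DC$, we can solve the cohomological equations and conjugate it to a
constant $\diag(\lambda_j)$, with the $|\lambda_j|$ distinct. Thus
$K_0(\Ad A_{E_0})=\Gamma_1\mathcal D\Gamma_2$, where the $\Gamma_i^{\pm1}$ are
multiplications by analytic matrices, and $\mathcal D$ is diagonal with entries
$e(k\alpha)-\lambda_i/\lambda_j$. For $1\le k\le3n^2$ these entries have modulus
at least $cn^{-2\tau}$. The part of $\Gamma_2X$ outside this range has norm
$O(e^{-cn})$. So $e^{-n^{1/3}}\ge cn^{-2\tau}$, which is false for large $n$.
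\end{proof}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}

There are two further ingredients: a localization criterion, and a way to locate
the dual Lyapunov exponents.

Regard $v$ as a function of $z=e(x)$. In the first representation, with $t=x$, the
operator \eqref{op} is $H=v(U)+\varepsilon\sum w_kV^{-k}$; we denote it by $H_x$.
Suppose that
\begin{equation}\label{factor}
H-E=Q_E\cP_E,\qquad \cP_E=U^m+\sum_{j=0}^{m-1}a_j(V)U^j,
\end{equation}
where the $a_j$ are analytic and $Q_E^{\pm1}$ have exponentially decaying kernels.
The \emph{dual cocycle} $A_E$ is the companion matrix with ones on the
superdiagonal and last row $(-a_0,\dots,-a_{m-1})$. If $u$ is polynomially bounded
and $H_xu=Eu$, then $f=(u,Uu,\dots,U^{m-1}u)$ satisfies $K_x(A_E)f=0$, and
$|f_n|=\sqrt m|u_n|$.

Multiplying $U-A_E(V)$ on the right by the lower triangular matrix
$(U^{i-j})_{i\ge j}$, and then performing row operations, gives
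$\cP_E\oplus I_{m-1}$. Only unipotent triangular matrices and constant unitaries
are used. In particular,
\begin{equation}\label{equiv}
K_x(A_E)=\Gamma_1\big((H_x-E)\oplus I_{m-1}\big)\Gamma_2,
\end{equation}
where the $\Gamma_i^{\pm1}$ have exponentially decaying kernels.

\begin{proposition}\label{crit}
Suppose that \eqref{factor} holds on $\Omega$ and that $A_E$ satisfies the
hypotheses of Proposition~\ref{rigid}. Then, for all $x$ outside a set of Hausdorff
dimension zero, $H_x$ has pure point spectrum in $\Omega\cap\R$. For these $x$,
if $u$ is an eigenfunction with eigenvalue $E\in\Omega$ and $\{A_E\}$ is
$h$-subcritical, then $\limsup_{|n|\to\infty}|n|^{-1}\log|u_n|\le-h$.
\end{proposition}
\begin{proof}
The spectral measures of $H_x$ are carried by the energies that admit a nonzero
polynomially bounded solution \cite{Ber}. We show that such solutions have the
stated decay if $E\notin\cS$, and that the phases admitting one with $E\in\cS$
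have dimension zero.

\emph{Step 1: decay.} Let $E\in\Omega\setminus\cS$ be real, write $A=A_E$, and let
$f\ne0$ be a polynomially bounded solution of $K_x(A)f=0$. Fix
$\delta\in(0,\frac12)$, and let $\Lambda_n$ be the interval of radius
$\lfloor(1-\delta)|n|\rfloor$ centred at $n$. If $d_{\Lambda_n}(x)\le\delta|n|$ for
all large $|n|$, then Lemma~\ref{basic}(d) gives
$|f_n|\le e^{-(h-h\delta-3\delta)|n|}$ for large $|n|$. As $\delta$ is arbitrary,
it suffices to exclude the possibility that $d_{\Lambda_n}(x)>\delta|n|$ for
infinitely many $n$.

For such $n$, Lemma~\ref{basic}(c) gives a $c|n|$-mode $\phi$ in $\Lambda_n$. Fix
$a$ with $f_a\ne0$, and put $r=\lfloor\delta|n|/10\rfloor$. By (d),
$d_{[a-r,a+r]}(x)\ge hr/3$, so there is also a $c|n|$-mode $\phi'$ in $[a-r,a+r]$.
Since $H_x-E$ is self-adjoint, \eqref{equiv} gives
\[
K_x^*(\Gamma_1^*)^{-1}\Gamma_2\phi'=\Gamma_2^*\Gamma_1^{-1}K_x\phi'.
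\]
Truncate $(\Gamma_1^*)^{-1}\Gamma_2\phi'$ to $[a-2r,a+2r]$ and normalize. We obtain
a unit vector $g$ with $\|K_x^*g\|\le e^{-c|n|}$. Set
\begin{align*}
\rho(\theta)&=e(x)\phi(\theta+\alpha)-A(\theta)\phi(\theta),\\
\rho'(\theta)&=e(-x)g(\theta-\alpha)-A(\theta)^*g(\theta).
\end{align*}
Both are $O(e^{-c|n|})$ uniformly in $\theta$, because their Fourier coefficients
decay exponentially away from an interval of length $O(|n|)$. The matrix function
$X(\theta)=\phi(\theta)g(\theta-\alpha)^*$ satisfies
\begin{equation}\label{sym}
AXA^{-1}-X(\cdot+\alpha)=e(-x)\big(A\phi\rho'^*A^{-1}-\rho g^*\big)=O(e^{-c|n|}).
\end{equation}

It remains to bound $X$ from below. Choose $\theta_0$ with $|\phi(\theta_0)|\ge1$.
Since $\rho$ is small and $A$ is invertible,
$|\phi(\theta_0+j\alpha)|\ge C^{-j}$ for $1\le j\le N=\lfloor\sqrt{|n|}\rfloor$.
The upper bound in Lemma~\ref{poly} gives
\[
\int\log|\phi|\ge-CN-C|n|N^{-\sigma_1}=-o(|n|).
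\]
The same argument applies to $g$. By Jensen's inequality,
$\|X\|_{L^2}\ge e^{-o(|n|)}$. So $X/\|X\|$ is a $c|n|$-mode of $K_0(\Ad A)$. It is
supported in $\pm[\delta|n|/2,3|n|]$, with the sign of $n$. Thus
$E\in Z_{\lfloor\delta|n|/2\rfloor}$ for infinitely many $n$, contradicting
$E\notin\cS$.

\emph{Step 2: the exceptional phases.} Fix a compact interval $I\subset\Omega$, a
number $h$ such that $\{A_E\}_{E\in I}$ is $h$-subcritical, and an integer $p$. For
$I'\subset I$, let $\Theta_p(I')$ be the set of $x$ such that, for some $E\in I'$,
the equation $K_x(A_E)f=0$ has a solution with
\[
|f_k|\le p(1+|k|)^p\ \text{ for all }k,\qquad |f_a|\ge1\ \text{ for some }|a|\le p.
\]
Let $I'$ be an interval of small length $\eta$. Fix $E'\in I'$ and put
$r=\lfloor h^{-1}\log(1/\eta)\rfloor$. For $x,f,a$ as above,
$\|WK_x(A_{E'})f\|\le C_p\eta$. So Lemma~\ref{basic}(d), applied to $A_{E'}$, gives
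$d_{[a-r,a+r]}(x)\ge hr/3$.

For each $a$, this inequality defines a set of measure at most $e^{-cr}$, by (b).
That set is a sublevel set of the trigonometric polynomial $\det(PK_x^*K_xP)$, of
degree $O(r)$, so it has $O(r)$ components. Hence $\Theta_p(I')$ is covered by
$C_p\log(1/\eta)$ arcs of length at most $\eta^c$. By Proposition~\ref{rigid}, for
any $b>0$ we can cover $\cS\cap I$ by intervals with $\sum\eta_i^b$ arbitrarily
small. It follows that $\dim_H\Theta_p(\cS\cap I)=0$. Now take a countable union
over $p$ and $I$.
\end{proof}

The second ingredient is a form of Rouch\'e's theorem.

\begin{lemma}\label{rouche}
Let $F$ be a matrix Laurent polynomial, and let $Y=Y(V)$ satisfy
$\|Y\|\,\|F(z)^{-1}\|<1$ on $|z|=e^{s_0}$. Then $s\mapsto D(F(e^sU)+Y)$ is affine
near $s_0$, with slope equal to the winding number of $\det F$ on that circle.
\end{lemma}
\begin{proof}
We have
\[
D(F(e^sU)+Y)=\int_\T\log|\det F(e^se(t))|\,dt
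+\operatorname{Re}\Tr\log\big(1+F(e^sU)^{-1}Y\big).
\]
The last trace is holomorphic in complex $s$ near $s_0$. It does not depend on
$\operatorname{Im}s$, since rotating $U$ is a trace-preserving automorphism. So it
is constant, and Jensen's formula gives the slope.
\end{proof}

In both theorems we may assume that $v$ has minimal period $1$. Indeed, if
$v(x)=\tilde v(kx)$, replace $(v,\alpha,x)$ by $(\tilde v,k\alpha,kx)$. Thus
$v(\xi z)\equiv v(z)$ with $|\xi|=1$ forces $\xi=1$.

\begin{proof}[Proof of Theorem~\ref{thmA}]
No constant in this proof depends on $\alpha$ or $w$. Fix $E_*\in v(\T)$. Choose
$b>0$ so that $v$ is holomorphic near the annulus $e^{-b}\le|z|\le e^b$ and
$v\ne E_*$ on its boundary. For $E$ near the closure of a small disc $\Omega$
centred at $E_*$, write $v-E=g_Ep_E$. Here $p_E$ is monic of degree $m\ge1$, with
all roots inside the annulus, and $g_E$ has no zeros near the annulus. Both are
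holomorphic in $E$.

\emph{Factorization.} Let $\mathfrak A$ be the Banach algebra of series
$\sum a_{jk}V^kU^j$ with norm $\sum|a_{jk}|e^{b|j|+\kappa|k|}$. Every
$Y\in\mathfrak A$ is uniquely of the form
\[
Y=Sp_E(U)+T,\qquad T=\sum_{j=0}^{m-1}t_j(V)U^j,\qquad \|S\|+\|T\|\le C\|Y\|.
\]
To see this, write $Y=\sum V^kY_k(U)$ and divide each $Y_k$ successively by the
linear factors $z-z_i$ of $p_E$. Each division is bounded, since
$(z^j-z_i^j)/(z-z_i)$ has norm at most $Ce^{b|j|}$. For small $\varepsilon$, the
contraction principle therefore solves
\[
Sp_E(U)+T=\varepsilon g_E(U)^{-1}\sum w_kV^{-k}-ST,
\]
with $S,T=O(\varepsilon)$ holomorphic in $E$. This gives \eqref{factor}, with
$Q_E=g_E(U)(1+S)$ and $\cP_E=p_E(U)+T$. If $\bar A_E$ is the constant companion
matrix of $p_E$, then $\|A_E-\bar A_E\|_\kappa\le C|\varepsilon|$. In particular
$A_E$ is invertible.

\emph{Subcriticality.} Fix $\delta>0$, and let $\varepsilon$ be small in terms of
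$\delta$. For $|y|\le3\kappa/4$, apply Lemma~\ref{rouche} with $F(z)=z-\bar A_E$
and $Y=\bar A_E-A_E^y(V)$. It applies at every $s_0$ at distance at least $\delta$
from the numbers $\log|z_i|$. By Lemma~\ref{thouless}, there are then as many
exponents $L_j(A_E^y)$ below $s_0$ as there are roots with $\log|z_i|<s_0$. So the
ordered exponents are within $2m\delta$ of the ordered $\log|z_i|$. The convex
functions $y\mapsto L^k(A_E^y)$ thus have slopes at most $16m^2\delta/\kappa$ in
modulus on $|y|\le\kappa/2$. For small $\delta$, Theorem~\ref{ajs}(ii) forces these
slopes to vanish. Hence the family is $\kappa/2$-subcritical.

\emph{Simplicity.} There is $E_0\in\Omega$ for which the roots of $p_{E_0}$ have
distinct moduli. Otherwise, two distinct local branches of roots would satisfy
$|z_i(E)|=|z_j(E)|$ on an open set. Then $z_i=\xi z_j$ for a constant $\xi\ne1$ of
modulus one, and $v(\xi z)\equiv v(z)$, which we have excluded. For small $\delta$,
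the exponents of $A_{E_0}$ are therefore distinct.

So Proposition~\ref{crit} applies in $\Omega$, with $h=\kappa/2$. Finitely many
such discs cover $v(\T)$, and for small $\varepsilon$ they cover the spectrum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $v=\sum_{|k|\le l}v_kz^k$ with $v_l\ne0$, and $H=v(U)+V+V^{-1}$. Then
\eqref{factor} holds for all $E\in\C$, with $Q_E=v_lU^{-l}$ and $m=2l$. The dual
cocycle is affine in $E$ and is a trigonometric polynomial in $\theta$. It is
invertible, since $a_0=v_{-l}/v_l$. The set $\Omega=\{E\in\C:L(E)>0\}$ is open. It
is connected, because its complement is a compact subset of $\R$.

\emph{Subcriticality.} We compute
$\Psi(s,y)=D\big(v(e^sU)+e^yV+e^{-y}V^{-1}-E\big)$ in two ways. The reduction to
companion form and Lemma~\ref{thouless} give
\begin{equation}\label{one}
\Psi(s,y)=\log|v_l|-ls+\sum_{j=1}^{2l}\max\big(L_j(A_E^y),s\big).
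\end{equation}
The pair $(V^{-1},U)$ obeys the same relation as $(U,V)$ and defines the same
trace. After multiplication by $e^{-y}V^{-1}$, our operator is a monic quadratic in
$e^{-y}V^{-1}$. Its companion matrix is, up to a phase shift and a swap of
coordinates, the Schr\"odinger cocycle with potential $v(e^se(x))$. Let
$\pm L(E,s)$ be its exponents, so that $L(E,0)=L(E)$. Then
\begin{equation}\label{two}
\Psi(s,y)=y+\max\big(L(E,s),-y\big)+\max\big(-L(E,s),-y\big),
\end{equation}
which equals $L(E,s)$ when $|y|\le L(E,s)$.

The convex function $s\mapsto L(E,s)=\Psi(s,0)$ is minimal at $s=0$. For real $E$
this holds because it is even. For non-real $E$ and complex $s$ near $0$, the
spectrum of $v(e^sU)+V+V^{-1}-E$ lies in a half-plane avoiding $0$. The trace of
its logarithm is then constant in $s$, as in Lemma~\ref{rouche}, so again $s=0$ is
a minimum. Hence, for $|y|\le L(E)$, the function $\Psi(\cdot,y)$ does not depend
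on $y$. By \eqref{one}, its corners, with multiplicity, are the $L_j(A_E^y)$. So
$A_E$ is a subcritical family on $\Omega$, and $\{A_E\}$ is $L(E)$-subcritical.

\emph{Simplicity.} Near $z=\infty$, use the conformal coordinate
$\zeta=(v(z)/v_l)^{1/l}=z+O(1)$. Write its inverse as
\[
z=\psi(\zeta)=\zeta\exp\Big(\sum_{j\ge1}c_j\zeta^{-j}\Big).
\]
For each $l$-th root of unity $\xi\ne1$, there is $j<l$ with $c_j(\xi^j-1)\ne0$.
Otherwise $\psi(\xi\zeta)=\xi\psi(\zeta)(1+O(\zeta^{-l}))$, so that
$v(\xi z)=v(z)+O(1)$ at infinity. Then $v_k\xi^k=v_k$ for $k\ge1$. Since
$v_{-k}=\overline{v_k}$, this holds for all $k$, which we have excluded.

Take $E_0=v_l\zeta_0^l$ large. Near infinity, the set $\{|v-E_0|\le2\}$ has $l$
pieces, indexed by the $l$-th roots of unity $\xi$. Each contains one root of
$v=E_0$, and on it
\[
\log|z|=\log|\zeta_0|+\operatorname{Re}\sum_{j<l}c_j(\xi\zeta_0)^{-j}
+O(|\zeta_0|^{-l}).
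\]
Along all but finitely many rays $\arg E_0=\mathrm{const}$, the main terms for
different $\xi$ differ by at least $c|\zeta_0|^{1-l}$ once $|E_0|$ is large. The
same argument, in the variable $1/z$, applies to the $l$ pieces near $0$. So we can
choose $E_0\in\Omega$ such that the $2l$ roots of $v=E_0$ are separated from each
other by circles $|z|=e^s$ on which $|v-E_0|>2=\|V+V^{-1}\|$. By
Lemma~\ref{rouche} and \eqref{one}, the same values of $s$ separate the $2l$
exponents of $A_{E_0}$.

Proposition~\ref{crit} now gives pure point spectrum in $\{L>0\}$, together with
$\limsup|n|^{-1}\log|u_n|\le-L(E)$. Conversely, the $n$-step transfer matrices have
determinant one and norm at most $e^{(L(E)+o(1))|n|}$ \cite{Fur}. Hence
$|u_n|^2+|u_{n+1}|^2\ge e^{-2(L(E)+o(1))|n|}$, which completes the proof.
\end{proof}

\end{document}
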